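# Closed flow lines of the Gaussian free field on annuli and tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\kappa\in(0,4)$, flow lines of the Gaussian free field in a simply connected domain are $\mathrm{SLE}_\kappa$-type curves. On an annulus or a torus, a flow line can merge with itself and close up. We determine the law of these closed flow lines. On a flat torus, almost surely every flow line closes up, all in one homology class, and the law of this class is an explicit theta series. The cyclic sequence of closed flow lines has the law of the sequence of upcrossings and downcrossings of a Brownian loop. Their intensity is the SLE loop measure weighted by an explicit function of conformal moduli. As a consequence we compute the SLE loop measure of every homotopy class on every torus. For $\kappa=8/3$ this confirms the Coulomb gas prediction for self-avoiding polygons.

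## 1 Introduction

The Schramm–Loewner evolution $\mathrm{SLE}_\kappa$ [Sch00] is closely tied to the Gaussian free field (GFF). For $\kappa\in(0,4)$, the variants $\mathrm{SLE}_\kappa(\underline\rho)$ are flow lines of the formal vector field $e^{ih/\chi}$, where $h$ is a GFF. In simply connected domains, the imaginary geometry of Miller and Sheffield [MS16a, MS17] describes these curves in detail. Yu [Yu22] used it to find their time reversal, and named the annulus as a further case to study.

On an annulus or a torus, a flow line can come back and merge with itself. For a smooth vector field on a torus, the first questions are whether the orbits close up, in which homology class, and how many closed orbits there are. We answer these questions for the GFF.

Related results are known for two values of $\kappa$. For $\kappa=2$, cycle-rooted spanning forests give discrete models of such loops [BD16, KK17, DG15]. For $\kappa=4$, level loops in an annulus are described by a Brownian bridge [ALS22]. Zhan [Zha21] constructed the SLE loop measure for general $\kappa$, and reports there that Benoist and Dubédat had been working on a construction by flow lines. Exact formulas for this measure on the sphere and the annulus appear in [ARS22, ACSW24, JSW26]. For open curves in multiply connected domains, see [AB24, HLW26].

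We now fix notation. Let $\kappa\in(0,4)$ and
$$\chi=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2,\qquad \lambda=\frac\pi{\sqrt\kappa},\qquad \lambda'=\frac{\pi\sqrt\kappa}4,\qquad r=2\lambda'.$$
Then $2\lambda=r+\pi\chi$. Let $\mathcal C=\mathbb C/2\pi i\mathbb Z$ and $A_L=\{0<\operatorname{Re}z<L\}\subset\mathcal C$. An annulus has *modulus* $L$ if it is conformally equivalent to $A_L$. We call the two ends of $\mathcal C$ west and east. If $f$ maps $A_L$ conformally onto an annulus in $\mathcal C$ and preserves the ends, we call $h\circ f-\chi\arg f'$ the field in *straight coordinates*.

**Definition 1.1.** A *cycle* is a simple closed curve that a flow line, started from a rational point, eventually traces periodically. A noncontractible cycle on $\mathcal C$ is an *up-cycle* or a *down-cycle* according to its orientation. In straight coordinates, the field has a constant boundary value on each side of it. For an up-cycle these are $c-\lambda'$ on the west and $c+\lambda'$ on the east, and for a down-cycle they are exchanged. We call $c$ the *level*.

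Let $T=\mathbb C/(\mathbb Z+\tau\mathbb Z)$. Let $h$ be the mean-zero GFF on $T$ plus an independent uniform constant in $[0,2\pi\chi)$. For a primitive lattice vector $\omega$, set
$$q=|\omega|^2/\operatorname{Im}\tau,\qquad L=2\pi/q .$$
Multiplication by $2\pi i/\omega$ identifies $T$ with $\mathcal C/(L+iy)\mathbb Z$ for some real $y$.

In these coordinates, cycles of class $\pm\omega$ with angle $0$ or $\pi$ have levels in $\mathcal L=\frac{\pi\chi}2+\pi\chi\mathbb Z$. The orientation and the level of a cycle determine its angle. Listing the pairs (orientation, level) from west to east gives a cyclic word $W_\omega(h)$, possibly empty. We consider it modulo a common shift of the levels by $2\pi\chi\mathbb Z$.

A periodic continuous function $X$ also defines such a word $W(X)$. List the upcrossings and downcrossings by $X$ of the intervals $I_c=[c-\lambda',c+\lambda']$, $c\in\mathcal L$, in order of completion.

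Next we recall the characterization of the SLE loop measure. Let $\mathbf c=1-6\chi^2$, and let $\Lambda^*(K,K')$ be the normalized mass of Brownian loops hitting both $K$ and $K'$ [FL13]. For a measure $\mu$ on simple loops in the sphere and a domain $U$, put
$$\mu_U=1_{\ell\subset U}\exp\big(\tfrac{\mathbf c}2\Lambda^*(\ell,U^c)\big)\,\mu .$$

**Theorem A** ([Zha21], [BJ24]). *The $\mathrm{SLE}_\kappa$ loop measure $\mu$ is Möbius invariant, and the family $(\mu_U)$ is conformally invariant. Any measure with these properties is a constant multiple of $\mu$, provided it gives finite mass to the loops that separate $0$ from $\infty$ and have conformal radius in $[1,e]$.*

On a torus we use determinants. Write $\det V$ for the zeta-regularized Dirichlet determinant of a flat bordered surface $V$, and put $\det T=\det'\Delta_T/\operatorname{area}(T)$. For a smooth noncontractible loop $\ell$ in an annulus $U\subset\Sigma$, let
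$$\Lambda_\Sigma(\ell,U)=\log\frac{\det U\,\det(\Sigma\setminus\ell)}{\det\Sigma\,\det(U\setminus\ell)} .\tag{1.1}$$
This extends continuously to Jordan curves. If $\Sigma$ has a boundary, it is the mass of Brownian loops in $\Sigma$ hitting both $\ell$ and $\Sigma\setminus U$ [Dub09]. The SLE loop measure $\mu_T$ on noncontractible loops of $T$ is defined by $\mu_U=e^{\mathbf c\Lambda_T/2}\mu_T$.

Our first result gives the law of the homology class.

**Theorem 1.2.** *Let $\kappa\in(0,4)$. Almost surely, every flow line of angle $0$ on $T$ started from a rational point ends in a cycle. There are finitely many such cycles, and they all lie in one primitive class $\pm\omega$. Moreover,*
$$\mathbb P[\text{the class is }\pm\omega]=\frac2{4-\kappa}\sum_{k\ge1}\Big(\kappa\,e^{-\pi\kappa k^2q/4}-4\,e^{-4\pi k^2q/\kappa}\Big).\tag{1.2}$$
*The expected number of these cycles in the class $\pm\omega$ is $\frac{2\kappa}{4-\kappa}\sum_{k\ge1}k\,e^{-\pi\kappa k^2q/4}$.*

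This is an analogue for imaginary geometry of Pinson's formula for percolation [Pin94]. As a check, let $\vartheta(g)=\sum_{w\in\mathbb Z+\tau\mathbb Z}e^{-\pi g|w|^2/\operatorname{Im}\tau}$. Poisson summation gives $\kappa\,\vartheta(\kappa/4)=4\,\vartheta(4/\kappa)$, which says exactly that (1.2) sums to one over the classes. We do not use this identity in the proof.

Formula (1.2) comes from the following description of the whole word.

**Theorem 1.3.** *Let $X$ be a Brownian bridge from $0$ to $0$ of duration $L$, extended periodically, plus an independent uniform constant in $[0,2\pi\chi)$. Then $W_\omega(h)$ and $W(X)$ have the same law.*

To describe the shapes of the cycles, let $\eta$ be the Dedekind function and set
$$D(t)=t\,\eta(it/\pi)^2,\qquad D_\tau=\operatorname{Im}\tau\,|\eta(\tau)|^4 .$$
For a noncontractible loop $\ell\subset T$, let $L_\ell$ be the modulus of $T\setminus\ell$. For a noncontractible loop $\ell\subset A_L$, let $L_0$ and $L_1$ be the moduli on its west and east sides. The *intensity* of a random collection of loops is its expected counting measure.

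**Theorem 1.4.** *There are constants $C,C'\in(0,\infty)$, depending only on $\kappa$, such that the following holds.*

*(a) Let $h$ be the GFF on $A_L$ with constant boundary values $b_0$ (west) and $b_1$ (east). Let $\nu_c^+$ and $\nu_c^-$ be the intensities of the up-cycles and down-cycles of level $c$. Then $\nu_c^+/w^++\nu_c^-/w^-=C\mu_{A_L}$ on noncontractible loops, where*
$$w^\pm=\Big(\frac{D(L)}{D(L_0)D(L_1)}\Big)^{3\chi^2}\exp\Big(\frac{(b_1-b_0)^2}{2L}-\frac{(c\mp\lambda'-b_0)^2}{2L_0}-\frac{(b_1-c\mp\lambda')^2}{2L_1}\Big).$$

*(b) On $T$, the intensity of the cycles of angle $0$, viewed as unoriented loops, is*
$$C'\,\big(D_\tau/D(L_\ell)\big)^{3\chi^2}e^{-r^2/2L_\ell}\,\mu_T(d\ell).$$

Define the function $n$ by
$$\int_0^\infty e^{-ut}n(t)\,dt=\frac{\sqrt{2u}}{2\sinh(r\sqrt{2u})}.\tag{1.3}$$

**Corollary 1.5.** *Up to a constant depending only on $\kappa$,*
$$\mu_T[\ell\text{ has class }\pm\omega,\ L_\ell\in dt]=\big(D(t)/D_\tau\big)^{3\chi^2}L^{3/2}t^{-1/2}\,n(L-t)\,dt,\qquad 0<t<L.$$
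*For $\kappa=8/3$, where $\mu_T$ is Werner's measure [Wer08], the mass of the class $\pm\omega$ is a universal constant times*
$$\frac{\eta(3iq/2)^3}{\sqrt{\operatorname{Im}\tau}\,|\eta(\tau)|^2}.\tag{1.4}$$

Formula (1.4) agrees with the Coulomb gas prediction for one noncontractible self-avoiding polygon [DSZ87].

On an annulus we find the cycles one at a time, using flow lines started from the boundary. A Brownian bridge then appears as in [ALS22]. A torus has no boundary to start from, and the main new step deals with this. We give the field a large period $a$. For each level there is then exactly one westmost up-cycle on the covering cylinder. By the Cameron–Martin formula, this fact becomes an equation in $a$ that determines the law of $L_\ell$, also when $a=0$. Theorem 1.4 combines Dubédat's partition function identities [Dub09] with Theorem A.

Theorem 1.4 identifies the sum over the two orientations. We expect each orientation to contribute one half, which would be the closed-loop form of reversibility, but we do not prove this. Theorems 1.2 and 1.3 do not use Theorem A.

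Section 2 recalls imaginary geometry and proves the basic properties of cycles. Section 3 proves Theorems 1.2 and 1.3. Section 4 proves Theorem 1.4 and Corollary 1.5, using a computation given in the appendix.

## 2 Preliminaries

Write $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$ and $\mathcal E(f)=\frac12(f,f)_\nabla$. The GFF is the standard Gaussian for this inner product. We use the language of conditioning for $\sigma$-finite measures as well. Let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$.

### 2.1 Flow lines and the imaginary geometry

We measure angles from the east, which differs from [MS16a, MS17] by a fixed rotation. We use the following facts.

**(F1)** [MS17, Theorems 1.1, 1.2]. The flow line of angle $\theta$ from a fixed point is a local set. Until it exits an open set $U$, it is determined by $h|_U$ modulo $2\pi\chi$. Given the line, the boundary values of $h+\theta\chi$ are $\chi$ times its winding, minus $\lambda'$ on the left and plus $\lambda'$ on the right. Flow lines are covariant under $h\mapsto h\circ f-\chi\arg f'$.

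In the plane, a flow line is a whole-plane $\mathrm{SLE}_\kappa(2-\kappa)$. So it never closes up, and it touches itself only by surrounding its past.

**(F2)** [MS17, Theorems 1.7, 1.11]. Suppose a flow line hits the right side of another one, or of its own past. The *height difference* is the boundary value on the right side of the arriving line minus the value on the side being hit. Both are read in conformal coordinates in which the two arcs are consecutive parts of a straight boundary.

The height difference lies in $(-\pi\chi,r)$. The lines cross if it is negative, merge if it is zero, and bounce if it is positive. In particular, lines whose angles differ by a multiple of $\pi$ do not cross. The symmetric statements hold on the left. Given some flow lines, the others are flow lines of the conditional field.

The range $(-\pi\chi,r)$ is the boundary hitting rule for $\mathrm{SLE}_\kappa(\underline\rho)$ [MS16a]. It therefore applies to any boundary arc with a constant boundary value.

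**(F3)** Fix an angle, a compact set and $\delta>0$. There are almost surely finitely many lines such that every line from a rational point of the set merges into one of them within distance $\delta$. Also, on each line, the points where it is joined by a line that has travelled less than $\delta$ are dense. Both statements follow from the continuity of space-filling SLE [MS17, Theorem 1.16].

By (F1) and (F3), a flow line is determined near each of its points by the nearby field. It can therefore be continued from chart to chart on any flat surface where the field is locally absolutely continuous with respect to a GFF. Facts (F2) and (F3) hold in each chart.

### 2.2 Cycles

Let $f$ be a conformal map between annuli in $\mathcal C$ that preserves the ends, and lift it to $\mathbb C$. The function $\arg\frac{f(z)-f(z')}{z-z'}$ has a continuous branch that vanishes when $z'=z+2\pi i$. Its value on the diagonal is our branch of $\arg f'$. This branch is single valued and obeys the chain rule.

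Suppose $f$ maps a straight annulus into another one and sends a boundary arc into the corresponding boundary circle. For $z$ on that arc, both differences above lie in the same half-plane, so $\arg f'=0$ on the arc. Hence:

$(*)$ The boundary value on an arc, in straight coordinates, does not change when we pass to a smaller annulus having that arc on its boundary.

Since $\log f'$ is single valued, $\arg f'$ has no flux. So the flux $\frac1{2\pi}\oint\partial_x u$ of a harmonic function $u$ can be computed in straight coordinates. It equals the mean east value minus the mean west value, divided by the modulus.

**Lemma 2.1.** *Let $\ell$ be a cycle on $\mathcal C$, or the west boundary of $A_L$, and let $b$ be the boundary value on its east side. Let $\ell'$ be a simple upward loop of level $c$ that is a flow line away from $\ell$. If $\ell'$ meets $\ell$ and has points strictly east of it, then $-\pi\chi<c+\lambda'-b<r$.*

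*In particular, two distinct up-cycles are disjoint if their levels are equal or differ by at least $2\lambda$.*

*Proof.* Some excursion $e$ of $\ell'$ from $\ell$ lies on the boundary of the east component of $\mathcal C\setminus(\ell\cup\ell')$. By $(*)$, in the annulus east of $\ell\cup e$ the boundary values are $c+\lambda'$ on $e$ and $b$ on $\ell$. The height difference at the end of $e$ is thus $c+\lambda'-b$, and (F2) applies. For two up-cycles this is the difference of their levels. If it were zero, the two cycles would merge and so coincide. ∎

For $a\in\mathbb R$, let $h_a=h+a\operatorname{Re}z/L$ on $T=\mathcal C/(L+iy)\mathbb Z$. This field is single valued on $\mathcal C$ and increases by $a$ under translation by $L+iy$.

**Lemma 2.2.** *Suppose that $a=0$, or that $a\in2\pi\chi\mathbb Q$ and $a\ge2\lambda$. Almost surely, the flow line of $h_a$ from a fixed point ends in a noncontractible cycle of $T$. If $a\ne0$, this cycle has class $\pm\omega$.*

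*Proof.* The line $\gamma$ never stops, so it crosses some small disc infinitely often. The branches of $h_a$ over that disc form finitely many classes modulo $2\pi\chi$. By (F3), two of the crossings merge, so $\gamma$ is eventually periodic.

As long as its trace contains no noncontractible loop, $\gamma$ lies in a simply connected subset of $T$ and behaves as a planar flow line. Planar lines do not close up. Hence there is a first time $t$ at which $\gamma$ forms a noncontractible loop. Let $s<t$ be maximal with $\gamma(s)=\gamma(t)$. The loop $\gamma[s,t]$ is simple, because a self-touching in between would have surrounded $\gamma(s)$.

Use straight coordinates on the side of this loop from which $\gamma$ arrives. The boundary value is constant along the loop except for a jump at $\gamma(s)$, which is the height difference. Since $\arg f'$ is single valued, this jump is, up to sign, the period of $h_a$ along the loop. That period is a multiple of $a$, so by (F2) it is zero. Thus $\gamma$ merges with itself. If $a\neq0$, zero period forces the class $\pm\omega$. ∎

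On $T$, take $h$ to have mean zero, and let $\nu_a^\pm$ be the intensity of the up-cycles or down-cycles of $h_a$ of level $c$, integrated over $c\in\mathbb R$. The level refers to a lift of the cycle to $\mathcal C$, and the integral does not depend on the choice of lift. Equivalently, we give the additive constant of $h$ Lebesgue measure and count the cycles of level $0$.

**Lemma 2.3.** *Sample $(h,\ell)$ by weighting the field by the number of cycles of a given level and orientation, and choosing one of them. Given $\ell$, the field off $\ell$ is a GFF with the boundary values of Definition 1.1. This holds on $A_L$, and on $T$ with a Lebesgue additive constant.*

*Proof.* By (F3), the cycles contained in an open set are determined by the field in that set. Let $S$ be a finite union of dyadic squares of side $2^{-m}$. The cycles whose covering by such squares and their neighbours equals $S$ are finite in number and determined by $h|_S$. So the Markov property of $h$ at $S$ survives the weighting.

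As $m\to\infty$, backward martingale convergence shows that the field off $\ell$ is a zero-boundary GFF plus a harmonic function $\mathfrak h_\ell$. Near each of its points, $\ell$ coincides with a flow line from a rational point. By [SS13, Lemma 3.11], $\mathfrak h_\ell$ has the boundary values in (F1). ∎

**Lemma 2.4.** *On loops of class $\omega$ in $T$,*
$$\nu_a^+(d\ell)=\exp\Big(\frac{a^2}{2L}-\frac{(a-r)^2-r^2}{2L_\ell}\Big)\,\nu_0^+(d\ell).\tag{2.1}$$
*On $A_L$, the measure $\nu_c^\pm$ depends on $(b_0,b_1,c)$ only through the exponential factor in $w^\pm$.*

*Proof.* It is enough to consider loops in a fixed annulus $U\subset T$. Choose a smooth function $f$ on $T$ that equals a branch of $H=a\operatorname{Re}z/L$ on $U$. Then $h_a$ and $h+f$ have the same cycles in $U$. By the Cameron–Martin formula and Lemma 2.3,
$$\frac{d\nu_a^+}{d\nu_0^+}(\ell)=\exp\big((\mathfrak h_\ell,f)_\nabla-\mathcal E(\hat f)\big),$$
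where $\hat f$ is harmonic off $\ell$ and agrees with $f$ on $\ell$.

Let $\psi$ be the harmonic function on the annulus $T\setminus\ell$ with value $0$ on its west boundary and $1$ on its east boundary. Then $\hat f=H-a\psi$, $(\psi,\psi)_\nabla=1/L_\ell$ and $(H,\psi)_\nabla=a/L$. Therefore
$$\mathcal E(\hat f)=\frac{a^2}{2L_\ell}-\frac{a^2}{2L}.$$
The function $f-H$ equals $0$ near the west boundary and $-a$ near the east boundary. So $(\mathfrak h_\ell,f)_\nabla$ is $-a$ times the flux of $\mathfrak h_\ell$. That flux is $-r/L_\ell$, which gives (2.1).

On $A_L$, apply the same computation to a linear function of $\operatorname{Re}z$, cut off near the two boundary circles. ∎

The formula for $\mathcal E(\hat f)$ also shows that $L_\ell\le L$.

### 2.3 Brownian upcrossings

An upcrossing of $I_c$ is a time interval $[\sigma,\sigma']$ on which $X$ goes from $c-\lambda'$ to $c+\lambda'$ and otherwise stays strictly inside $I_c$. Excursions of Brownian motion reach height $r$ at rate $1/2r$ per unit local time. Until they do so, they are three-dimensional Bessel processes [RY99, Chapter XII]. The function $n$ in (1.3) is $1/2r$ times the density of the time this process takes to hit $r$.

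Hence, for a bridge from $b_0$ to $b_1$ of duration $L$, the pair $(\sigma,L-\sigma')=(t_0,t_1)$ has intensity
$$\frac{p_{t_0}(c-\lambda'-b_0)\;n(L-t_0-t_1)\;p_{t_1}(b_1-c-\lambda')}{p_L(b_1-b_0)}\,dt_0\,dt_1 .\tag{2.2}$$
For a Brownian loop of duration $L$ with a Lebesgue additive constant, the time $t$ spent outside an upcrossing of $I_0$ has intensity
$$\frac{L\,n(L-t)\,p_t(r)}{p_L(0)}\,dt.\tag{2.3}$$
Given the upcrossing, the rest of the loop is a bridge from $\lambda'$ to $-\lambda'$ of duration $t$.

## 3 Proof of Theorems 1.2 and 1.3

We begin with the annulus. Let $\mathcal L$ be any translate of $\pi\chi\mathbb Z$. For $c\in\mathcal L$, put
$$J(c)=(c-\pi\chi-\lambda',\,c+\lambda'),$$
an interval of length $2\lambda$. Given a path $X$ and a state $c_1\in\mathcal L$ with $X_0\in J(c_1)$, define *records* as follows. In state $c$, wait until $X$ leaves $J(c)$.

- If it leaves at the top, record (up, $c$) and move to state $c+\pi\chi$.
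- If it leaves at the bottom, record (down, $c-\pi\chi$) and move to state $c-\pi\chi$.

The records (up, $c$) and (down, $c$) alternate, and they occur at successive visits of $X$ to $c+\lambda'$ and $c-\lambda'$. So the word $W(X)$ of a periodic path obeys this rule.

**Proposition 3.1.** *Let $h$ be the GFF on $A_L$ with boundary values $b_0,b_1$, and let $b_0\in J(c_1)$. We can couple $h$ with a Brownian bridge $X$ from $b_0$ to $b_1$ of duration $L$, and with simple loops $\ell_1,\dots,\ell_N$ ordered from west to east, one for each record made before time $L$, so that the following holds.*

*(i) The loop $\ell_j$ has the orientation and level of the $j$th record. If this record is made at time $\sigma_j$, the annulus east of $\ell_j$ has modulus $L-\sigma_j$.*

*(ii) Each $\ell_j$ that avoids the west boundary is a cycle. Every cycle with level in $\mathcal L$ is one of the $\ell_j$.*

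*(iii) Suppose the annulus is the complement in $T$ of a cycle with level in $\mathcal L$, that $a=0$, and that $c_1$ is the state following this cycle. Then every $\ell_j$ is a cycle on $T$. Every other cycle with level in $\mathcal L$ that avoids the east boundary is one of the $\ell_j$.*

*Proof.* Write $J(c_1)=(y_-,y_+)$. From a fixed point of the west boundary, start the flow line whose left and right sides have values $y_-$ and $y_+$ in straight coordinates. We call it the *exploring line*.

For $L=\infty$ it is a radial $\mathrm{SLE}_\kappa(\rho_L;\rho_R)$ with
$$\rho_L=(y_--b_0)/\lambda,\qquad \rho_R=(b_0-y_+)/\lambda;$$
see [MS16a, MS17, AY24]. For finite $L$, its law is absolutely continuous with respect to this one while it stays away from the east boundary.

Both weights lie in $(-2,0)$ and their sum is $-2$. So the line continues through its visits to the west boundary. It reaches its continuation threshold exactly when it has gone around the annulus and hits its own opposite side, and it then merges with itself. The loop it closes is either upward with east value $y_+$, or downward with east value $y_-$. These are the two possible first records. If the line never closes, it tends to the east boundary.

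Parametrize the line so that the unexplored annulus has modulus $L-t$ at time $t$. Let $X_t$ be the mean of the boundary values on the west boundary of this annulus, in straight coordinates. The conditional mean of $h$ has flux
$$F_t=\frac{b_1-X_t}{L-t}.$$
Until the line reaches $\{\operatorname{Re}z=L-\delta\}$, let $Y$ be $b_1$ minus the average of $h$ on that circle, divided by $\delta$. Given the exploration up to time $t$, the variable $Y$ is Gaussian with mean $F_t$ and variance $1/\delta-1/(L-t)$.

Hence $F_t$ is a Brownian motion run at time $1/(L-t)-1/L$. Equivalently, $X$ is a Brownian bridge from $b_0$ to $b_1$. This is the time change used in [ALS22].

Before the line closes, $X_t$ is a nontrivial average of $y_-$, $b_0$ and $y_+$, so it lies in $J(c_1)$. When the line closes, $X_t$ equals $y_+$ or $y_-$. Thus the line closes exactly when $X$ leaves $J(c_1)$, and this defines $\ell_1$. East of $\ell_1$ we again have a GFF with constant boundary values, so we repeat the construction in the new state. The strong Markov property gives (i). The procedure stops after finitely many steps, with an exploring line that tends to the east boundary.

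Each exploring line bounces off the previous loop in the way prescribed by (F2). So the $\ell_j$ are flow lines of $h$ away from the west boundary. In case (iii) they are flow lines everywhere.

Finally, let $\ell$ be a cycle with level in $\mathcal L$ that avoids the east boundary. Suppose it lies east of the current loop and differs from it. The next exploring line almost surely starts off $\ell$, and by (F2) it cannot cross $\ell$. So it closes up, weakly west of $\ell$. Since the procedure stops, $\ell=\ell_j$ for some $j$. ∎

**Corollary 3.2.** *If $b_0\le c-\lambda'$, the up-cycles of level $c$ in $A_L$ correspond bijectively to the upcrossings of $I_c$ by $X$. For all $b_0,b_1$, the image of $\nu_c^+$ under $(L_0,L_1)$ is (2.2).*

*Proof.* Take $c\in\mathcal L$ and $c_1\le c$. The records (up, $c$) are then the upcrossings of $I_c$. By Lemma 2.1, the corresponding loops avoid the west boundary. This proves the first claim, and shows that the $L_1$-marginal agrees with that of (2.2).

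Now put $s=c-\lambda'-b_0$. By Lemma 2.4, both measures depend on $s$ through $e^{-s^2/2L_0}$ and a common constant factor. Their $L_1$-marginals agree for every $s\ge0$. Uniqueness of the Laplace transform in $1/L_0$ shows that the measures agree. Lemma 2.4 extends this to all boundary values. ∎

The next proposition is the key step on the torus.

**Proposition 3.3.** *The image of $\nu_0^+$ under $\ell\mapsto L_\ell$ is (2.3).*

*Proof.* Fix $a\in2\pi\chi\mathbb Q$ with $a>4r+2\lambda$, and fix $c\in\mathbb R$. Let $\mathcal U_c$ be the set of lifts to $\mathcal C$ of up-cycles of $h_a$ that have level $c$. By Lemma 2.1, the elements of $\mathcal U_c$ are disjoint, so they are ordered from west to east.

*Step 1: $\mathcal U_c$ is almost surely nonempty.* By Lemma 2.2 there is a cycle, of level $c_0$ say. Its complement is an annulus with west value at most $c_0+\lambda'$ and east value at least $c_0+a-\lambda'$.

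By Lemma 2.3 and Corollary 3.2, for any given $c'\in[c_0+r,c_0+a-r]$ this annulus almost surely contains an up-cycle of level $c'$. This settles the claim unless $c$ is within $r$ of $c_0+a\mathbb Z$. In that case, first take $c'=c_0+a/2$ and then repeat the argument from the new cycle.

*Step 2: the chance of being westmost.* Sample $\ell\in\mathcal U_c$ as in Lemma 2.3. Let $A$ be the annulus between $\ell-(L+iy)$ and $\ell$. It has modulus $L_\ell$, west value $c-a+\lambda'$ and east value $c-\lambda'$.

The translates of $\ell$ have levels in $c+a\mathbb Z$. By Lemma 2.1, no other element of $\mathcal U_c$ meets them. So the elements of $\mathcal U_c$ west of $\ell$ correspond to the up-cycles in $A$ with levels $c+ka$, $k\ge0$. By Corollary 3.2 and the Gaussian tail of the maximum of a bridge, there are finitely many of these. Together with Step 1, this shows that $\mathcal U_c$ almost surely has a unique westmost element.

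If $A$ contains an up-cycle of level $c+ka$ with $k\ge1$, it also contains one of level $c$. Indeed, apply Lemma 2.3 and Corollary 3.2 on the west side of that cycle. Thus $\ell$ is westmost exactly when $A$ contains no up-cycle of level $c$. By Corollary 3.2, the conditional probability of this event is the probability that a bridge from $c-a+\lambda'$ to $c-\lambda'$ of duration $L_\ell$ stays below $c+\lambda'$. This equals $1-e^{-2ar/L_\ell}$.

*Step 3: a functional equation.* Integrate over $c\in[0,a)$. Each up-cycle of $T$ has exactly one lift with level in this interval. Therefore
$$\int\big(1-e^{-2ar/L_\ell}\big)\,\nu_a^+(d\ell)=a .\tag{3.1}$$
Define $\Phi(s)=\int e^{(r^2-s^2)/2L_\ell}\,\nu_0^+(d\ell)$. Since $L_\ell\le L$, (3.1) shows that $\nu_a^+$ is finite. By (2.1), $\Phi(s)$ is then finite for large $s$, and (3.1) reads
$$\Phi(a-r)-\Phi(a+r)=a\,e^{-a^2/2L}.$$
By continuity this holds for all large real $a$. Since $\Phi(s)\to0$ as $s\to\infty$, telescoping gives, for large $s$,
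$$\Phi(s)=\sum_{k\ge0}x_k\,e^{-x_k^2/2L},\qquad x_k=s+(2k+1)r.\tag{3.2}$$

*Step 4: inversion.* For the measure (2.3), the corresponding transform is
$$\frac{L}{p_L(0)}\int_0^L n(L-t)\,p_t(s)\,dt .$$
By (1.3), the Laplace transform in $L$ of this convolution is
$$\frac{e^{-s\sqrt{2u}}}{2\sinh(r\sqrt{2u})}=\sum_{k\ge0}e^{-x_k\sqrt{2u}}.$$
So the convolution equals $\sum_k(x_k/L)\,p_L(x_k)$, and we recover (3.2). Uniqueness of the Laplace transform in $1/L_\ell$ completes the proof. ∎

**Proof of Theorem 1.3.** Consider the cycles of angles $0$ and $\pi$ in the class $\pm\omega$. They do not cross by (F2), and there are finitely many by (F3). By Lemma 2.3, we may apply Proposition 3.1(iii) in the complement of any one of them.

Call an up-cycle a *valley* if its western neighbour is a down-cycle of the same level. We make two observations.

First, a nonempty word contains a valley. Explore from an up-cycle of level $c$. The bridge runs from $c+\lambda'$ to $c-\lambda'$ and almost surely passes below $c-\lambda'$ before its final time, so we find a down-cycle. In the same way, exploring from a down-cycle finds an up-cycle. The first such up-cycle follows a down-cycle of the same level, and by (iii) no cycle lies between them.

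Second, an up-cycle $\ell$ of level $c$ is a valley if and only if the last loop found in $T\setminus\ell$ is a down-cycle of level $c$. In that case the exploration finds all cycles other than $\ell$.

To see this, suppose $\ell$ is a valley. By Lemma 2.1, its neighbour does not touch it from the west. So the neighbour is found, and it is the last loop found. Conversely, suppose the last loop is a down-cycle of level $c$. The final exploring line is then in state $c$ and runs to the east boundary. Its right side has value $c+\lambda'$, like that of $\ell$, so it hits $\ell$ with height difference zero and merges. It would have to cross any further cycle, which is impossible.

Now let $w$ be a nonempty cyclic word with $v(w)$ valleys. Then $v(w)\,\mathbb P[W_\omega(h)=w]$ is the expected number of valleys from which the word $w$ is read. The up-cycles of each of the two angles have intensity $\nu_0^+/2\pi\chi$. Given such a cycle $\ell$, the records are those of a bridge from $\lambda'$ to $-\lambda'$ of duration $L_\ell$, with the levels shifted. So this expectation is determined by the image of $\nu_0^+$ under $L_\ell$, which is (2.3).

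The same computation applies to $W(X)$. An upcrossing of $I_c$ is a valley exactly when the last record of the complementary bridge is (down, $c$). In that case no other crossing is completed during the upcrossing, because $X$ stays in $J(c)$. By Section 2.3, the two expectations are equal.

Thus the two laws agree on all nonempty words that contain a valley. Neither law charges any other nonempty word, so they also agree on the empty word. ∎

**Proof of Theorem 1.2.** Lemma 2.2 shows that every flow line ends in a noncontractible cycle, and (F3) shows that there are finitely many cycles. Simple loops in different primitive classes must cross, so by (F2) there is only one class up to sign.

A nonempty word contains cycles of both angles. So the class is $\pm\omega$ exactly when $W_\omega(h)$ is nonempty. Let $R$ be the range of $X$. The word $W(X)$ is nonempty exactly when $\mathcal L$ meets $[\min X+\lambda',\max X-\lambda']$. By Theorem 1.3, the required probability is
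$$\mathbb E\min\Big(1,\frac{(R-r)_+}{\pi\chi}\Big)=\frac{\mathbb E(R-r)_+-\mathbb E(R-2\lambda)_+}{\pi\chi}.$$
The classical law of the range of a bridge is
$$\mathbb P[R>x]=2\sum_{k\ge1}\Big(\frac{4k^2x^2}L-1\Big)e^{-2k^2x^2/L},$$
which gives $\mathbb E(R-x)_+=2x\sum_{k\ge1}e^{-2k^2x^2/L}$. Substituting $x=r$, $x=2\lambda$ and $L=2\pi/q$ yields (1.2).

The down-cycles for $\omega$ are the up-cycles for $-\omega$. So the expected number of cycles of angle $0$ is $2|\nu_0^+|/2\pi\chi$. By Proposition 3.3 and the computation in its Step 4, $|\nu_0^+|=\Phi(r)=\sum_{k\ge1}2kr\,e^{-2k^2r^2/L}$. This gives the stated formula. ∎

## 4 Proof of Theorem 1.4

Let $V$ be an annulus of modulus $t$ whose constant boundary values, in straight coordinates, differ by $s$. Put
$$\mathcal W(V)=D(t)^{-3\chi^2}e^{-s^2/2t}.$$
Extend $\mathcal W$ multiplicatively to disjoint unions, and put $\mathcal W(T)=D_\tau^{-3\chi^2}$. For an annulus $\Sigma$, or for $\Sigma=T$, define
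$$m_\Sigma^\pm(d\ell)=\frac{\mathcal W(\Sigma)}{\mathcal W(\Sigma\setminus\ell)}\,\nu^\pm(d\ell),\qquad m_\Sigma=m_\Sigma^++m_\Sigma^- .$$
Here $\nu^\pm$ is $\nu_c^\pm$ on an annulus and $\nu_0^\pm$ on $T$. On $A_L$ we have $m^\pm=\nu_c^\pm/w^\pm$.

By Lemma 2.4, $m_\Sigma^\pm$ does not depend on the boundary values or on the level. By (F1), $m_\Sigma$ is invariant under conformal maps of annuli. Maps that exchange the two ends exchange $m^+$ and $m^-$.

**Lemma 4.1.** *Let $U$ be a noncontractible annulus with smooth boundary, compactly contained in $\Sigma$. On noncontractible loops of $U$,*
$$m_U^\pm=K\exp\big(\tfrac{\mathbf c}2\Lambda_\Sigma(\ell,U)\big)\,m_\Sigma^\pm .$$
*Here $K=1$ if $\Sigma$ is an annulus, and $K$ depends only on $\kappa$ if $\Sigma=T$.*

The lemma is proved in Appendix A.

**Proof of Theorem 1.4.** We follow the patching strategy of [BD16]. Every simple loop in the sphere is noncontractible in some annulus $U$. On such loops, set
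$$m=\exp\big(-\tfrac{\mathbf c}2\Lambda^*(\ell,U^c)\big)\,m_U .$$
For $U'\subset U$ we have $\Lambda^*(\ell,U'^c)-\Lambda^*(\ell,U^c)=\Lambda_U(\ell,U')$ [FL13]. So by Lemma 4.1, this definition does not depend on $U$. The conformal invariance of $m_U$ for annuli then shows that $m$ is Möbius invariant, and that its associated family of measures on domains is conformally invariant.

It remains to check the finiteness condition in Theorem A. By Corollary 3.2, the image of $m_{A_L}$ under $(L_0,L_1)$ has density proportional to
$$n(L-L_0-L_1)\,\Big(\frac{L}{L_0L_1}\Big)^{1/2}\Big(\frac{D(L_0)D(L_1)}{D(L)}\Big)^{3\chi^2}.\tag{4.1}$$
Take the annulus $\{e^{-L/2}<|z|<e^{L/2}\}$ and let $L\to\infty$. For a fixed loop, $\Lambda^*(\ell,U^c)=-\log L+\text{const}+o(1)$ [FL13]. Also $D(t)\sim te^{-t/6}$ and $3\chi^2-\frac12=-\frac{\mathbf c}2$, so the powers of $L$ cancel.

By Fatou's lemma, the $m$-mass of the loops that separate $0$ from $\infty$ and have conformal radius in $[1,e]$ is at most a constant times
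$$\int_0^\infty n(t)\,e^{\chi^2t/2}\,dt .$$
By (1.3), $n(t)$ decays like $e^{-2t/\kappa}$. Since $\chi^2/2=2/\kappa-1+\kappa/8<2/\kappa$, the integral is finite.

The measure $m$ is nonzero by (4.1), so Theorem A gives $m=C\mu$. This proves (a).

For (b), Lemma 4.1 now shows that $m_T$ is a multiple of $\mu_T$, with a constant depending only on $\kappa$. For either orientation, $\mathcal W(T\setminus\ell)=D(L_\ell)^{-3\chi^2}e^{-r^2/2L_\ell}$. The cycles of angle $0$ have intensity $(\nu_0^++\nu_0^-)/2\pi\chi$, and (b) follows. ∎

**Proof of Corollary 1.5.** The first formula follows from Theorem 1.4(b) and Proposition 3.3, since $e^{r^2/2t}p_t(r)/p_L(0)=\sqrt{L/t}$.

For $\kappa=8/3$ we have $3\chi^2=1/2$ and $r\sqrt{2u}=2\pi\sqrt{u/3}$. The mass of the class is therefore proportional to
$$D_\tau^{-1/2}L^{3/2}\int_0^L\eta(it/\pi)\,n(L-t)\,dt .$$
Euler's expansion $\eta(it/\pi)=\sum_{j\in\mathbb Z}(-1)^je^{-(6j+1)^2t/12}$ gives the classical transform
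$$\int_0^\infty e^{-ut}\eta(it/\pi)\,dt=\frac{\pi\sinh(2\pi\sqrt{u/3})}{\sqrt u\,\cosh(\pi\sqrt{3u})}.$$
Multiplying by (1.3), the convolution has Laplace transform
$$\frac{\pi}{\sqrt2\cosh(\pi\sqrt{3u})}=\sqrt2\,\pi\sum_{k\ge0}(-1)^ke^{-(2k+1)\pi\sqrt{3u}}.$$
Inverting term by term, $L^{3/2}$ times the convolution is proportional to
$$\sum_{k\ge0}(-1)^k(2k+1)\,e^{-3\pi q(2k+1)^2/8}.$$
By Jacobi's identity, this sum is $\eta(3iq/2)^3$. ∎

## A Proof of Lemma 4.1

The computation is a loop version of the partition function identities in [Dub09]. Fix the orientation and the level, and let $\Gamma=\partial U$. Let $P$ be the law of $h|_\Gamma$, and let $P_\ell$ be its conditional law given the cycle $\ell$, as in Lemma 2.3. Let $\nu_U^\varphi$ be the intensity of cycles for the GFF on $U$ with boundary data $\varphi$.

Disintegrating the joint intensity of $(\ell,h|_\Gamma)$ in the two possible orders gives
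$$\frac{d\nu_U^\varphi}{d\nu_\Sigma}(\ell)=\frac{dP_\ell}{dP}(\varphi).\tag{A.1}$$
Both $P$ and $P_\ell$ are Gaussian. On $T$, the constant mode of $P$ carries Lebesgue measure. Their inverse covariances are the Neumann jump operators $N$ and $N_\ell$ of $\Gamma$ in $\Sigma$ and in $\Sigma\setminus\ell$, which differ by a smoothing operator.

Let $\mathfrak h$ and $\mathfrak h_\ell$ be the corresponding mean functions. The right side of (A.1) is
$$e^{\Lambda_\Sigma(\ell,U)/2}\exp\Big(\tfrac12\langle\varphi-\mathfrak h,N(\varphi-\mathfrak h)\rangle-\tfrac12\langle\varphi-\mathfrak h_\ell,N_\ell(\varphi-\mathfrak h_\ell)\rangle\Big).\tag{A.2}$$
The first factor is the ratio of the Gaussian normalizations. On an annulus it is identified in [Dub09, Section 2]. On $T$ it is given by the gluing formula of [BFK92], up to a universal constant.

By the Cameron–Martin formula, both sides of (A.1) are continuous in $\varphi$. So we may take $\varphi$ to be the smooth data that are constant in the straight coordinates of $U$.

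Expression (A.2) and all the moduli involved are continuous functions of the Jordan curve $\ell$. It is therefore enough to evaluate (A.2) for smooth $\ell$. In that case, write $\mathcal E_V$ for the energy of the mean field on $V$. By orthogonality,
$$\tfrac12\langle\varphi-\mathfrak h,N(\varphi-\mathfrak h)\rangle=\mathcal E_U+\mathcal E_{\Sigma\setminus U}-\mathcal E_\Sigma .$$
The same identity holds with $\ell$ removed from $U$ and $\Sigma$. So the exponent in (A.2) equals
$$\mathcal E_U-\mathcal E_{U\setminus\ell}-\mathcal E_\Sigma+\mathcal E_{\Sigma\setminus\ell}.$$

Let $V$ be one of the annular pieces, with modulus $t$, straightening map $f:A_t\to V$, and boundary values differing by $s$. Since $\arg f'$ has no flux,
$$\mathcal E_V=\frac{s^2}{2t}+\chi^2\,\mathcal E(\arg f').$$
The cylinder $A_t$ is flat with geodesic boundary, and $\log|f'|$ is harmonic and conjugate to $\arg f'$. The Polyakov–Alvarez formula [OPS88] therefore gives
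$$\mathcal E(\arg f')=3\log(\det A_t/\det V).$$
The determinant $\det A_t$ is a constant multiple of $D(t)$. Hence, up to a constant factor for each piece,
$$e^{-\mathcal E_V}=\mathcal W(V)\,(\det V)^{3\chi^2}.$$
The same identity holds for $V=T$, because $\mathcal E_T=0$ and $\det T$ is a constant multiple of $D_\tau$ [OPS88]. These determinants are scale invariant, so the constants do not depend on $\omega$. When $\Sigma$ is an annulus, the constants cancel.

By (1.1), the four determinants combine to $e^{-3\chi^2\Lambda_\Sigma(\ell,U)}$. We obtain
$$\frac{d\nu_U}{d\nu_\Sigma}(\ell)=K\,e^{(\frac12-3\chi^2)\Lambda_\Sigma(\ell,U)}\;\frac{\mathcal W(U\setminus\ell)\,\mathcal W(\Sigma)}{\mathcal W(U)\,\mathcal W(\Sigma\setminus\ell)} .$$
Since $\frac12-3\chi^2=\frac{\mathbf c}2$, this is the claim. ∎

## References

[AB24] J. Aru and P. Bordereau. SLE and its partition function in multiply connected domains via the Gaussian free field and restriction measures. arXiv:2405.20148.

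[ACSW24] M. Ang, G. Cai, X. Sun and B. Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.

[ALS22] J. Aru, T. Lupu and A. Sepúlveda. Extremal distance and conformal radius of a CLE$_4$ loop. *Ann. Probab.* 50, 2022.

[ARS22] M. Ang, G. Remy and X. Sun. The moduli of annuli in random conformal geometry. arXiv:2203.06590.

[AY24] M. Ang and P. Yu. Radial conformal welding in Liouville quantum gravity. arXiv:2411.19810.

[BD16] S. Benoist and J. Dubédat. An SLE$_2$ loop measure. *Ann. Inst. Henri Poincaré Probab. Stat.* 52, 2016.

[BFK92] D. Burghelea, L. Friedlander and T. Kappeler. Meyer–Vietoris type formula for determinants of elliptic differential operators. *J. Funct. Anal.* 107, 1992.

[BJ24] G. Baverez and A. Jego. The CFT of SLE loop measures and the Kontsevich–Suhov conjecture. arXiv:2407.09080.

[DG15] J. Dubédat and R. Gheissari. Asymptotics of height change on toroidal Temperleyan dimer models. *J. Stat. Phys.* 159, 2015.

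[DSZ87] P. Di Francesco, H. Saleur and J.-B. Zuber. Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models. *J. Stat. Phys.* 49, 1987.

[Dub09] J. Dubédat. SLE and the free field: partition functions and couplings. *J. Amer. Math. Soc.* 22, 2009.

[FL13] L. Field and G. Lawler. Reversed radial SLE and the Brownian loop measure. *J. Stat. Phys.* 150, 2013.

[HLW26] C. Huang, M. Liu and H. Wu. Gaussian free field in annulus: BPZ equations and crossing probabilities for level lines. arXiv:2607.27786.

[JSW26] S. Jin, X. Sun and B. Wu. Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT. arXiv:2611.27767.

[KK17] A. Kassel and R. Kenyon. Random curves on surfaces induced from the Laplacian determinant. *Ann. Probab.* 45, 2017.

[MS16a] J. Miller and S. Sheffield. Imaginary geometry I: interacting SLEs. *Probab. Theory Related Fields* 164, 2016.

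[MS17] J. Miller and S. Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. *Probab. Theory Related Fields* 169, 2017.

[OPS88] B. Osgood, R. Phillips and P. Sarnak. Extremals of determinants of Laplacians. *J. Funct. Anal.* 80, 1988.

[Pin94] H. Pinson. Critical percolation on the torus. *J. Stat. Phys.* 75, 1994.

[RY99] D. Revuz and M. Yor. *Continuous Martingales and Brownian Motion*. Springer, third edition, 1999.

[Sch00] O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. *Israel J. Math.* 118, 2000.

[SS13] O. Schramm and S. Sheffield. A contour line of the continuum Gaussian free field. *Probab. Theory Related Fields* 157, 2013.

[Wer08] W. Werner. The conformally invariant measure on self-avoiding loops. *J. Amer. Math. Soc.* 21, 2008.

[Yu22] P. Yu. Time-reversal of multiple-force-point chordal $\mathrm{SLE}_\kappa(\underline\rho)$. arXiv:2211.04581.

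[Zha21] D. Zhan. SLE loop measures. *Probab. Theory Related Fields* 179, 2021.
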